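\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\St}{\mathit{St}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\y}{\mathsf y}
\newcommand{\bt}{\mathbf t}

\title{Quantum Steenrod Operations from Gromov--Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

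\begin{abstract}
For an odd prime $p$, we show that all quantum Steenrod operations of a semipositive symplectic manifold without $p$-torsion are determined by its rational genus zero Gromov--Witten invariants and its classical topology. If the manifold is monotone of dimension $2n$ and $p>2n+2$, we obtain a closed formula. The operation is conjugate to quantum multiplication by the classical Steenrod power, through an explicit operator built from the small quantum product and the $p$-adic Gamma class. As an application, Steenrod uniruledness implies uniruledness in the sense of Gromov--Witten theory. In particular, a semipositive manifold carrying a Hamiltonian pseudo-rotation is uniruled.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Quantum Steenrod operations deform the Steenrod powers of a symplectic manifold by $\mb Z/p$-equivariant counts of holomorphic spheres \cite{Fuk,Wil,Sei23,SW}. They obstruct Hamiltonian pseudo-rotations \cite{She,BSWX} and control the singularity of the quantum connection \cite{Chen,PS}. A basic question is whether they are new invariants, or whether they can be computed from ordinary Gromov--Witten invariants.

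Only parts of them have been computed in this way. Covariant constancy determines the contributions of curve classes below the first $p$-fold multiples \cite{SW}. For cohomology classes of degree two, Lee \cite{Lee} proposed that the operation is the $p$-curvature of the quantum connection; see \cite{Lee,BLP,PS,Rez26,Sei26} for results in this direction. For monotone symplectic quotients of contractible spaces, Xu \cite{Xu} related the operations to classical ones through an equivariant quantum Kirwan map, which is itself an equivariant count.

In this paper we answer the question for cohomology classes of all degrees and for all curve classes. The main ingredient is a fixed point formula which expresses an equivariant count modulo $p$ through rational virtual classes, including those of the $p$-fold covered spheres.

\subsection{Assumptions and notations}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with first Chern class $c_1$. The following two conditions are assumed throughout.

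\begin{hyp}\label{hyp1}
{\bf (Semipositivity)} No $A\in\pi_2(M)$ satisfies $\omega(A)>0$ and $3-n\le c_1(A)<0$.
\end{hyp}

\begin{hyp}\label{hyp2}
{\bf (No torsion)} $p$ is an odd prime and $H^*(M;\mb Z)$ has no $p$-torsion.
\end{hyp}

The closed formula needs one more condition.

\begin{hyp}\label{hyp3}
{\bf (Monotonicity and large prime)} On $\pi_2(M)$, the class $[\omega]$ is a positive multiple of $c_1$. Moreover, $p>2n+2$.
\end{hyp}

We write $G=\mb Z/p$, with generator $\tau$, and $\zeta=e^{2\pi i/p}$. The symbols $\mb Z_{(p)}$ and $\mb Z_p$ denote the $p$-local and the $p$-adic integers. Curve classes $A$ are taken modulo torsion, and the Novikov variable $q^A$ has degree $2c_1(A)$. The Poincar\'e pairing is $(\cdot,\cdot)$ and the small quantum product is $\ast$. Koszul signs are suppressed.

Let $t$ and $\theta$ be the generators of $H^*(BG;\mb F_p)$, of degrees $2$ and $1$. For $b\in H^*(M;\mb F_p)$, the quantum Steenrod operation of Seidel--Wilkins \cite{SW} is a series of degree $p|b|$,
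\[
Q\Sigma_b=\sum_A q^A\,Q\Sigma_{b,A},\qquad Q\Sigma_{b,A}:H^*(M;\mb F_p)\to H^*(M;\mb F_p)[t,\theta].
\]
Its term $Q\Sigma_{b,0}$ is the cup product with the total Steenrod power $\St(b)$.

\subsection{Reconstruction from Gromov--Witten invariants}

Consider the lattice
\[
\mb L(M)=\ch\big(K^*(M)\otimes\mb Z_{(p)}\big)\subset H^*(M;\mb Q).
\]
The leading terms of its elements span $H^*(M;\mb Z_{(p)})$. Atiyah \cite{At} explained how such a lattice encodes the classical Steenrod powers. Our first result is the quantum counterpart of this fact.

\begin{thma}\label{thma}
Under Hypotheses \ref{hyp1} and \ref{hyp2}, all operations $Q\Sigma_b$ are determined by the rational genus zero Gromov--Witten invariants of $M$, its rational Chern classes, and $\mb L(M)$.

More precisely, let $M'$ satisfy the same hypotheses. Suppose that a graded ring isomorphism $H^*(M;\mb Q)\to H^*(M';\mb Q)$ preserves the pairings, the Chern classes, the lattices $\mb L$, and all primary genus zero invariants, curve classes being identified by duality. Then the induced isomorphism of cohomology with $\mb F_p$-coefficients intertwines all $Q\Sigma_{b,A}$.
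\end{thma}

Let $\pt$ be the class dual to a point. One calls $M$ {\bf Steenrod uniruled} over $\mb F_p$ if $Q\Sigma_{\pt}(1)\neq\St(\pt)$. One calls it {\bf uniruled} if some rational genus zero invariant $\langle \pt,a_2,\dots,a_k\rangle_A$ with $A\ne0$ is nonzero.

Bai--Shelukhin--Wilkins--Xu \cite{BSWX} proved that a manifold with a pseudo-rotation is Steenrod uniruled over every $\mb F_p$. Here a pseudo-rotation is a Hamiltonian diffeomorphism with finitely many periodic points such that, for every iterate and over every field, the total dimension of the local Floer cohomology of the contractible fixed points is $\dim H^*(M)$. They expected Steenrod uniruledness to imply the nonvanishing of an ordinary Gromov--Witten invariant. The proof of Theorem \ref{thma} gives this, with a point constraint.

\begin{cor}\label{cor:uniruled}
Under Hypotheses \ref{hyp1} and \ref{hyp2}, if $M$ is Steenrod uniruled over $\mb F_p$, then it is uniruled. In particular, a closed semipositive symplectic manifold which admits a pseudo-rotation is uniruled.
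\end{cor}

Earlier results in this direction, due to \c{C}ineli--Ginzburg--G\"urel \cite{CGG} and Rezchikov \cite{Rez21}, conclude that the quantum product is deformed.

\subsection{The closed formula}

Define Givental's operator by
\begin{equation}\label{eq:S}
S(q,t)\,a=a+\sum_{A\ne0}q^A(\ev_2)_*\Big(\frac{\ev_1^*a}{t-\psi_2}\cap[\Mbar_{0,2}(M,A)]^{\rm vir}\Big).
\end{equation}
In the monotone case it is computed recursively from the operator $c_1\ast$; see \eqref{eq:div}.

Let $\Gamma_p$ be Morita's Gamma function, the continuous function on $\mb Z_p$ with $\Gamma_p(m)=(-1)^m\prod_{0<j<m,\,p\nmid j}j$ for positive integers $m$. Its Taylor series at $0$ and the Chern roots $r_1,\dots,r_n$ of $TM$ define
\[
\Gamma_p(TM/t)=\prod_{i=1}^n\Gamma_p(r_i/t)\in H^*(M;\mb Q_p)[t^{-1}].
\]
Consider the degree-preserving substitution
\[
F(q^A)=q^{pA}\,(-t^{p-1})^{-c_1(A)}.
\]
Applying it to the Novikov variables in $\ast$ and in $S(q,pt)$ gives a product $\ast_F$ and an operator $S(F(q),pt)$. Set
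\begin{equation}\label{eq:Phi}
\Phi=S(q,t)^{-1}\circ\Gamma_p(TM/t)\circ S(F(q),pt).
\end{equation}
Up to rescaling, this is the Frobenius structure whose convergence was studied by Bai--Pomerleano--Seidel \cite{BPS}.

\begin{thma}\label{thmb}
Assume Hypotheses \ref{hyp1}--\ref{hyp3} and discard all $q^A$ with $c_1(A)\ge p(n+1)$. Then the coefficients of $\Phi$ and $\Phi^{-1}$ preserve $H^*(M;\mb Z_p)$, and for every $b\in H^*(M;\mb F_p)$,
\begin{equation}\label{eq:main}
Q\Sigma_b\equiv\Phi\circ\big(\St(b)\ast_F\big)\circ\Phi^{-1}\pmod p.
\end{equation}
\end{thma}

For degree reasons $Q\Sigma_{b,A}=0$ when $c_1(A)>pn+n$, so \eqref{eq:main} computes the whole operation. For these primes $\St(b)=\sigma_b\,t^{(p-1)|b|/2}\,b$, where $\sigma_b\in\mb F_p^\times$ depends only on $|b|$ and equals $(-1)^{|b|/2}$ if $|b|$ is even.

\begin{cor}\label{cor:small}
Under Hypotheses \ref{hyp1}--\ref{hyp3}, the quantum Steenrod operations are determined by the small quantum cohomology ring over $\mb Z_{(p)}$ and the Chern classes. If $M$ is Steenrod uniruled over $\mb F_p$, then a three-point invariant $\langle\pt,a,c\rangle_A$ with $A\neq0$ is nonzero.
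\end{cor}

\begin{rem}
For $b=D$ of degree two, \eqref{eq:main} agrees with Lee's prediction. Let $\partial_Dq^A=(D\cdot A)q^A$ and $\nabla=t\partial_D+D\ast$. By \eqref{eq:div}, $\Phi^{-1}\nabla\Phi=t\partial_D+D\ast_F$. The two summands commute modulo $p$, and $(D\ast_F)^p$ vanishes in the given range. Hence the right side of \eqref{eq:main} is $\nabla^p-t^{p-1}\nabla$.
\end{rem}

\begin{rem}
The proof recovers a count modulo $p$ as the leading term of a $K$-theoretic trace. Bai--Lee \cite{BL} proposed such a passage from quantum Adams operations to quantum Steenrod operations in the setting of quasimaps. We evaluate the trace by the decomposition of symmetric curves into stems and tails, which is due to Givental--Tonita \cite{GT}. A cancellation of poles at roots of unity, similar to Proposition \ref{prop:int}, was found for quiver varieties by Koroteev--Smirnov \cite{KS}. The use of a norm-coherent coordinate, as in \eqref{eq:LT}, for power operations goes back to Ando \cite{Ando}.
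\end{rem}

\subsection{A conjecture about the general situation}

We do not treat $p=2$, manifolds with $p$-torsion, or manifolds which are not semipositive. In the last case the operations are defined by Bai--Xu \cite{BX}. Our comparison of a count with an index (Proposition \ref{prop:count}) does not apply to their definition.

\begin{conj}
Theorem \ref{thma} and Corollary \ref{cor:uniruled} hold without Hypothesis \ref{hyp1}.
\end{conj}

\section{Quantum Steenrod operations and descendant invariants}\label{sec2}

\subsection{Constraints}

A {\bf constraint} of codimension $k$ is a smooth map $f:Y\to M$ from a closed stably complex manifold of dimension $2n-k$. It defines classes $[Y]\in H^k(M;\mb Z)$ and $f_!1\in K^k(M)$, and
\[
\ch(f_!1)=f_*\Td(TY-f^*TM)=[Y]+\text{terms of higher degree}.
\]

\begin{lemma}\label{lem:constraint}
The classes of constraints span $H^*(M;\mb Z_{(p)})$. If $\ell\in\mb L(M)$ is concentrated in degrees $k,k+2,\dots$, then a multiple of $\ell$ by an integer prime to $p$ equals $\ch(f_!1)$ for a constraint of codimension $k$.
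\end{lemma}

\begin{proof}
The differentials in the Atiyah--Hirzebruch spectral sequences for complex bordism and $K$-theory are torsion. By Hypothesis \ref{hyp2} they vanish after localization at $p$. Hence some homogeneous basis of $H^*(M;\mb Z_{(p)})$ is represented by constraints, and the corresponding classes $\ch(f_!1)$ form a basis of $\mb L(M)$. The element $\ell$ involves only those of codimension $k+2i$ with $i\geq0$. Replacing such a $Y$ by $Y\times(\mb{CP}^1)^i$ makes the codimension $k$ without changing $\ch(f_!1)$.
\end{proof}

\subsection{The equivariant count}\label{subsec:count}

On $S^2=\mb C\cup\{\infty\}$ mark the input $z_0=0$, the output $z_\infty=\infty$, and the points $z_j=\zeta^j$ for $1\le j\le p$. Let $\tau$ act by multiplication by $\zeta$. As in \cite{SW}, $t$ is the equivariant first Chern class of $T_0S^2$. Fix a generic compatible almost complex structure $J$.

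Take constraints $Y_a,Y_b,Y_c$ with classes $a,b,c$. For an inhomogeneous term $\nu$, consider maps $u:S^2\to M$ of class $A$ with $\bar\partial_Ju=\nu(u)$, together with a point of $Y_a\times Y_b^p\times Y_c$ lying over $(u(z_0),\dots,u(z_p),u(z_\infty))$. Let $\mc M_A(\nu)$ be the stable map compactification of this space. Its virtual dimension is $-2N$, where
\begin{equation}\label{eq:N}
2N=|a|+p|b|+|c|-2n-2c_1(A).
\end{equation}

For a generic equivariant family $\nu_w$, $w\in S^\infty$, the unconstrained solutions define a pseudocycle in each finite approximation of the Borel construction of $M^{p+2}$. By definition, $(Q\Sigma_{b,A}(a),c)$ is the element of $H^{2N}(BG;\mb F_p)$ obtained by pairing it with $a\times b^{\times p}\times c$. In \cite{SW} this pairing is evaluated with Morse cochains; we evaluate it with the constraints. It is the reduction of an integral class, so it vanishes unless $N$ is a nonnegative integer. In that case
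\begin{equation}\label{eq:mA}
(Q\Sigma_{b,A}(a),c)=m_A\,t^N,
\end{equation}
where $m_A$ is the number of solutions over a $2N$-cell.

Explicitly, choose a generic family $\nu_w$ on the unit sphere of $\mb C^N$, invariant under simultaneous multiplication of $w$ and of the coordinate on $S^2$ by $\zeta$. The spaces $\mc M_A(\nu_w)$ are then empty. Extend the family generically over the ball, with no symmetry. By semipositivity there are finitely many solutions, all regular and with domain $S^2$. Their signed number is $m_A$. We put $m_A=0$ if $N<0$.

\subsection{Descendant invariants}

We use the rational virtual classes of $\Mbar_{0,k}(M,A)$ given by global Kuranishi charts \cite{AMS1,AMS2,HS}. They satisfy the usual axioms and, for semipositive $M$, give the classical three-point invariants \cite{Hir}. We recall three standard consequences of the axioms; see for example \cite{CG}.

For $D\in H^2(M)$,
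\begin{equation}\label{eq:div}
(t\partial_D+D\cup)\circ S=S\circ(t\partial_D+D\ast).
\end{equation}
Secondly,
\begin{equation}\label{eq:unit}
(S(q,t)a,\,S(q,-t)c)=(a,c).
\end{equation}
Thirdly, for a power series $\bt(z)$ with cohomology coefficients there is a power series $f(z)$ such that
\begin{equation}\label{eq:tangent}
\bt(z)+\sum_{A\neq0}q^A(\ev_2)_*\frac{\ev_1^*\bt(-\psi_1)}{z-\psi_2}=S(q,z)f(z).
\end{equation}
Here and below the virtual class is omitted from the notation. If $\bt'$ corresponds to $f'$, the topological recursion relation gives
\begin{equation}\label{eq:trr}
\sum_Aq^A\big\langle\bt(-\psi),\,b,\,\bt'(-\psi)\big\rangle_A=(b\ast f(0),\,f'(0)).
\end{equation}

In the monotone case, \eqref{eq:div} with $D=c_1$ determines the coefficient of $q^A$ in $S$ from the lower ones by inverting $t\,c_1(A)+[c_1\cup,\cdot\,]$. So the coefficients of $S^{\pm1}$ with $c_1(A)<p$ are $p$-integral.

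\section{The fixed point formula}\label{sec3}

\subsection{Global charts}

We need the following compact moduli spaces. The first are the spaces $\Mbar_{0,k}(M,A)$, $k\geq1$, and their fibre products with constraints; on these $G$ acts trivially. The second are the spaces $\mc M_A(0)$.

For the third, suppose $N$ is a nonnegative integer. Extend the family $\nu_w$ of Subsection \ref{subsec:count} from the sphere to the ball \emph{equivariantly}, so that it vanishes near $w=0$. Let $\mc N$ be the union of the spaces $\mc M_A(\nu_w)$ over the open ball. It is compact, because there are no solutions over the sphere.

Let $\mf M_{0,k}$ be the smooth stack of prestable genus zero curves and $\pi$ the projection of the universal curve. The virtual tangent bundle of $\Mbar_{0,k}(M,A)$ is
\[
T=R\pi_*\ev^*TM+T\mf M_{0,k},
\]
where $R\pi_*$ denotes the index bundle. Each constraint adds $TY-TM$. For $\mc M_A(0)$ one also subtracts the tangent space of $\Mbar_{0,p+2}$ at $(z_0,\dots,z_\infty)$. This is the reduced regular representation $\rho$ of $G$. For $\mc N$ one further adds $\mb C^N$.

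These are equivariant virtual complex bundles, up to trivial real summands. When $\dim Y_b$ is odd, this uses the fact that the real reduced regular representation of $G$ has a complex structure.

\begin{prop}[Abouzaid--McLean--Smith]\label{prop:chart}
Let $\mc M$ be one of these spaces. There are a compact Lie group $\mathbf K$, a smooth $\mathbf K\times G$-manifold $\mc T$ with finite stabilizers, an equivariant vector bundle $\mc E\to\mc T$, and a continuous equivariant section $s$, such that $\mc M=s^{-1}(0)/\mathbf K$ as orbispaces. Along $s^{-1}(0)$, the bundle $T\mc T-\mathrm{Lie}\,\mathbf K-\mc E$ is stably equivariantly isomorphic to $T$.
\end{prop}

This is the construction of \cite[Sections 4--6]{AMS1}; see also \cite{AMS2,HS}, and \cite{Hir} for group actions. It applies to $\mc N$ by viewing solutions as stable maps to $S^2\times M$, for an almost complex structure depending on $w$. All auxiliary choices can be made $G$-invariant. A constraint is imposed by multiplying $\mc T$ by $Y$ and adding $TM$ to $\mc E$.

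We use the following features of the construction. A point of $\mc T$ is a curve with a projective framing and a map solving the equation up to an element of a finite-dimensional space of perturbations. The space $\mc T$ is a topological submersion over a smooth variety of framed curves. The section $s$ sets the perturbation to zero and makes the framing unitary. The smooth structure on $\mc T$ is obtained by equivariant smoothing after a stabilization; we need it only to apply the index theorem.

\subsection{Sectors}

For $h\in G$, the {\bf inertia space} of $\mc M$ over $h$ consists of the points of $\mc M$ together with an isomorphism to their translate by $h$. Such an isomorphism is an automorphism $g$ of finite order of the domain $C$, with $u\circ g=u$, which permutes the marked points as $h$ does. For $\mc M=\mc N$ and $h=\tau$ we necessarily have $w=0$.

The fixed loci $(\mc T^\gamma,\mc E^\gamma,s)$, for $\gamma\in\mathbf K\times\{h\}$, are charts for the inertia space. They define its rational virtual class, oriented by the fixed part of $T$.

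Suppose now that the equation is unperturbed. Since $g$ fixes a marked point, no power of $g$ exchanges the branches at a node. A node is {\bf balanced} if its stabilizer acts on the two tangent lines by inverse characters. Cut $C$ at the unbalanced nodes. From each $g$-orbit of the resulting pieces choose one piece $C_v$. Let $g_v$ be the first power of $g$ preserving $C_v$, and let $m_v$ be its order on $C_v$.

If $m_v>1$, then $g_v$ rotates a chain of components of $C_v$. It fixes the nodes of this chain and two smooth points, the {\bf ends}, and it acts freely elsewhere. To see this, start at the special point of $C_v$ nearest to a fixed marked point; it is fixed by $g_v$. Then use that an automorphism of finite order which is trivial on one side of a balanced node is trivial on the adjacent component too.

Mark on $C_v/g_v$ the images of the marked points, of the cut nodes and of the ends. This gives a point of some space $\Mbar_{0,k_v}(M,B_v)$. Let $\mc S_v$ be the moduli space of the triples $(C_v,u,g_v)$ with their special points. The map
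\begin{equation}\label{eq:cover}
\mc S_v\to\Mbar_{0,k_v}(M,B_v)
\end{equation}
is pulled back from the stack of balanced cyclic covers over $\mf M_{0,k_v}$. That stack is smooth, and it is flat, proper and quasi-finite over $\mf M_{0,k_v}$. We give $\mc S_v$ the pulled-back virtual class.

A {\bf sector} is the part of the inertia space with given discrete data: the tree of pieces, the action on it, the classes $B_v$, and the eigenvalues at the special points.

\begin{lemma}\label{lem:sector}
\begin{enumerate}
\item The virtual class of the inertia space does not depend on the chart. Integrals over it of characteristic classes of the eigenbundles of $T$ are unchanged when the inhomogeneous term varies in a family with compact total moduli space.
\item For the unperturbed equation, a sector is, up to a finite cover depending only on its discrete data, the fibre product over copies of $M$ of the spaces $\mc S_v$ and the constraints. Its virtual class is the product of the virtual classes, cut down by the diagonals.
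\item Suppose a sector has a distinguished unbalanced node separating two fixed marked points. Then it is exactly the fibre product of sectors for the two sides, again with the product virtual class. On it
\[
T=T'+T''-TM+(L'\otimes L'')^{-1},
\]
where $T',T''$ belong to the two sides and $L',L''$ are the cotangent lines at the node.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the doubling argument which proves the uniqueness of global charts \cite{AMS1,HS}. Given two charts, form a third whose points carry both framings and both perturbations. Each of the given charts is recovered by imposing those equations which belong to the other, and dividing by the free action of the other's group. These equations are transverse, because each space of perturbations already makes the linearized operator surjective. Such modifications preserve the virtual class; compare \cite{Par}. They also restrict to fixed loci, since a surjective equivariant operator is surjective on invariant parts. Together with a chart for the total family, this proves (1).

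For (2), let $\mf B$ be the stack of curves with an automorphism of the given type. It is smooth, being locally a fixed locus in a smooth deformation space. Exactly the balanced nodes can be smoothed in it. So up to a finite cover it is the product of the stacks of cyclic covers for the pieces.

The sector is the space of invariant $J$-holomorphic maps over $\mf B$. One finite-dimensional reduction of this problem is the fixed locus in the chart for $\mc M$. For a second one, pull back to $\mf B$ the charts for the spaces $\Mbar_{0,k_v}(M,B_v)$, pull back their perturbations to the covers, and add the matching conditions at the cut nodes to the section. Invariant holomorphic sections on a cover are the holomorphic sections on the quotient, and the same holds for cokernels. So this is a reduction of the same problem, with the same complex orientation. Its virtual class is the product described in (2). The doubling argument, applied to invariant maps over $\mf B$, identifies the two classes.

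The proof of (3) is the same, with only one node cut. In this case $\mf B$ is exactly a product. The formula for $T$ comes from the normalization sequence and the smoothing parameter of the node.
\end{proof}

\subsection{The eigenbundles}

Consider a piece with $m=m_v>1$ and ends $x_1,x_2$. Let $g_v$ act on $T_{x_1}C_v$ by $\xi$. All $\psi$-classes below belong to the \emph{quotient} curve, so the cotangent line of $C_v$ at $x_i$ has first Chern class $\psi_i/m$.

Let $\iota$ be the gluing map from the union of the boundary divisors whose node separates $x_1$ from $x_2$. At this node let $\psi'$ be the class on the side of $x_1$, and $\psi''$ the class on the side of $x_2$.

The virtual bundle $E=\ev^*TM-\omega_{\log}^{-1}$ is pulled back from the quotient curve. At marked points and nodes it restricts to $TM-1$. For $0<j<m$ let $W_j$ be the part of its index bundle on $C_v$ on which $g_v$ acts by $\xi^{-j}$. Let $W_0$ be the index bundle of $E(-x_2)$ on the quotient. Put
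\[
\kappa_j(\psi)=\frac{e^{j\psi/m}-1}{e^\psi-1}.
\]

\begin{lemma}\label{lem:grr}
On $\mc S_v$,
\begin{multline}\label{eq:grr}
\ch W_j-\ch W_0=-\ch(E_{x_1})\,\kappa_j(\psi_1)+\ch(E_{x_2})\,\kappa_j(-\psi_2)\\
+\iota_*\Big(\ch(E_{\rm node})\,\frac{\kappa_j(\psi'')-\kappa_j(-\psi')}{\psi'+\psi''}\Big).
\end{multline}
The $\xi^{-j}$-eigenbundle of $R\pi_*\ev^*TM+T\mf M$ for the pointed curve $C_v$ has Chern character $\ch W_j+\eta$. Here $\eta$ is a boundary class of rank zero which does not depend on $j$.
\end{lemma}

\begin{proof}
The bundle $W_j$ is the index bundle of $E$ twisted by a flat orbifold line bundle, with ages $j/m$ at $x_1$ and $1-j/m$ at $x_2$. The Grothendieck--Riemann--Roch formula for twisted curves \cite{Chi,Tseng} writes $\ch W_j$ as a sum of three kinds of terms. Set $h_a(\psi)=e^{a\psi}/(e^\psi-1)-1/\psi$.
\begin{itemize}
\item There is a fibre integral, which does not depend on the ages.
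\item A marked point of age $a$ contributes $-\ch(E)\,h_a(\psi)$.
\item A node whose branch $\psi''$ has age $a$ contributes the pushforward of the class $\ch(E)\,(h_a(\psi'')-h_a(-\psi'))/(\psi'+\psi'')$.
\end{itemize}
The same formula with ages $0$ and $1$ computes $\ch W_0$. Since $h_{j/m}-h_0=\kappa_j$, the difference is \eqref{eq:grr}.

The formula just used is an identity on the smooth algebraic stack of twisted curves with a vector bundle. A Hermitian connection on $TM$ makes $\ev^*TM$ a continuous family of holomorphic bundles, whose index bundle is the one occurring in $T$. Hence the identity pulls back to $\mc S_v$.

Finally, $T\mf M$ is the sum of the logarithmic tangent complex $-R\pi_*\omega_{\log}^{-1}$ and the pushforward of the normal line of the boundary, which has one local summand for each node. The fixed nodes are balanced, so they contribute only to the invariant part. The other nodes form free orbits, so they contribute the same Chern character to every eigenbundle.
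\end{proof}

\subsection{The count as a trace}

On a sector, a bundle splits into eigenbundles of $g$. To a Chern root $x$ of the eigenbundle with eigenvalue $\xi$ we attach the {\bf multiplicative root} $Q=\xi e^x$. Let $\ch_g$ be the sum of the multiplicative roots, and put
\begin{equation}\label{eq:Td}
\Td_g=\prod_{\xi=1}\frac{x}{1-Q^{-1}}\ \prod_{\xi\ne1}\frac1{1-Q^{-1}}.
\end{equation}
For $\mc M$ of even virtual dimension and an equivariant virtual bundle $W$, define
\[
\chi_h(\mc M,W)=\int\ch_g(W)\,\Td_g(T),
\]
the integral being over the inertia space over $h$. We omit $W$ when it is trivial.

The function $h\mapsto\chi_h(\mc M,W)$ is a \emph{virtual character of $G$}. Indeed, after a stabilization $\mc E$ is complex and $\mc T/\mathbf K$ is a stably complex orbifold. The section $s$ pulls the Thom class of $\mc E$ back to a compactly supported $K$-theory class. Twist the Dirac operator by this class and by $W$, on the double of a compact neighbourhood of $\mc M$. By Kawasaki's index theorem \cite{Kaw}, applied to the quotient by $G$ and to all characters of $G$, the index has character $\chi_h(\mc M,W)$.

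\begin{prop}\label{prop:count}
If $N$ is an integer, then $(1-\zeta^{-1})^{-N}\chi_\tau(\mc M_A(0))$ lies in $\mb Z[\zeta]$ and is congruent to $m_A$ modulo $1-\zeta$.
\end{prop}

\begin{proof}
For $N<0$ this follows from the integrality of $\chi_\tau$. Let $N\geq0$. The inertia spaces of $\mc N$ and of $\mc M_A(0)$ over $\tau$ coincide, together with their virtual classes. The tangent bundles differ by $\mb C^N$, on which $g$ acts by $\zeta$. So the number in question is $\chi_\tau(\mc N)$. Being the value of a virtual character, it is congruent to $\chi_1(\mc N)$.

Now forget the symmetry. Deform the family $\nu_w$, relative to the boundary sphere, to the generic family of Subsection \ref{subsec:count}. By Lemma \ref{lem:sector}(1) the number $\chi_1$ does not change. At the end the moduli space is a finite set of regular points without automorphisms, so $\chi_1=m_A$.
\end{proof}

\subsection{Proof of Theorem \ref{thma}}

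Denote by $\ell_a,\ell_b,\ell_c$ the classes $\ch(f_!1)$ of the three constraints. We claim that $\chi_\tau(\mc M_A(0))$ is given by a universal expression in these classes, the Chern classes of $M$, and the primary genus zero invariants.

The constraints $Y_a$ and $Y_c$ contribute the insertions $\ell_a$ and $\ell_c$. The fixed part of $Y_b^p$ is the diagonal. Since $\prod_{j=0}^{p-1}(1-\zeta^je^{-x})=1-e^{-px}$, this constraint contributes the insertion
\[
\sum_{i\geq0}p^i(\ell_b)_{|b|+2i},
\]
multiplied by a constant which depends only on $|b|$ and $n$.

By Lemma \ref{lem:sector}, each sector contributes an integral over a product of spaces $\Mbar_{0,k_v}(M,B_v)$, contracted along a tree by the diagonal of $M$. Apart from the insertions, the integrand is a universal polynomial in the Chern characters of the eigenbundles of $T$. These come from the nodes and from the eigenbundles of the $g_v$ on the pieces; an orbit of pieces or nodes contributes the induced representation.

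By Lemma \ref{lem:grr} and the untwisted Grothendieck--Riemann--Roch formula \cite{FP,CG}, these Chern characters are sums of products of the following classes: $\psi$-classes, pullbacks of $\ch(TM)$, fibre integrals $\pi_*(\ev^*\ch(TM)\,c_1(\omega_{\log})^i)$, and pushforwards of such classes from the boundary. As in \cite{FP}, a fibre integral is removed by adding a marked point, and a boundary class by the splitting axiom. The $\psi$-classes are then removed by the divisor equation and the topological recursion relation. This proves the claim.

Now let $M'$ be as in the theorem, and let $a,b,c$ be homogeneous classes. By Lemma \ref{lem:constraint}, after multiplying them by integers prime to $p$ we can choose constraints in $M$ and $M'$ whose classes $\ell_a,\ell_b,\ell_c$ correspond. The two traces are then equal. By Proposition \ref{prop:count} and \eqref{eq:mA}, so are the structure constants of $Q\Sigma_{b,A}$. \qed

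\begin{proof}[Proof of Corollary \ref{cor:uniruled}]
Suppose $M$ is not uniruled. Let $Y_b$ be a point and $A\neq0$. The reduction above expresses $\chi_\tau(\mc M_A(0))$ as a sum of terms, each of which is a tree of primary invariants contracted along the edges. In each term one insertion is a multiple of $\pt$, and at least one vertex has a nonzero curve class.

At a vertex of class zero with a point insertion, all other insertions must have degree zero. So such a vertex passes a point insertion on to each of its neighbours. Hence some vertex of nonzero class has a point insertion, and the term vanishes (compare \cite{HLR}). Thus $Q\Sigma_{\pt,A}=0$.

For the second assertion choose an odd prime satisfying Hypothesis \ref{hyp2} and apply the theorem of \cite{BSWX} quoted in the introduction. Their definition of the operation is compared with the classical one in \cite[Appendix A]{BSWX}.
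\end{proof}

\section{Stems and tails}\label{sec4}

From now on Hypothesis \ref{hyp3} is in force, and all $q^A$ with $c_1(A)\ge p(n+1)$ are discarded. We fix an embedding $\overline{\mb Q}\subset\overline{\mb Q}_p$.

\subsection{A $p$-adic Todd class}

By Lubin--Tate \cite{LT} there is a unique series $\y(Q)\in\mb Z_p[[Q-1]]$ with leading term $Q-1$ such that
\[
\y(Q^p)=p\,\y(Q)+\y(Q)^p.
\]
Uniqueness gives $\y(Q^\epsilon)=\epsilon\,\y(Q)$ for every $(p-1)$-st root of unity $\epsilon\in\mb Z_p$. Moreover, the $\y(\zeta^jQ)$ are the roots of the polynomial $X^p+pX-\y(Q^p)$. Therefore
\begin{equation}\label{eq:LT}
\y(Q^{-1})=-\y(Q),\qquad \y(e^x)=x+O(x^p),\qquad\prod_{j=1}^{p-1}\y(\zeta^jQ)=p+\y(Q)^{p-1}.
\end{equation}
The element $\varpi=\y(\zeta)$ is a uniformizer of $\mb Z_p[\zeta]$, and $\varpi^{p-1}=-p$.

A {\bf $p$-sector} is a part of the inertia space on which the order of $g$ is a power of $p$, possibly $1$. On $p$-sectors define $\mf T_g$ by replacing $1-Q^{-1}$ with $\y(Q)$ in \eqref{eq:Td}. For an equivariant line bundle $L$ and $\varphi\in\mb Z_p[[Q-1]]$ put
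\[
I_h(\mc M,\varphi(L))=\sum_{p\text{-sectors over }h}\int\varphi(\ch_gL)\,\mf T_g(T).
\]
The advantage of $\mf T_g$ is that it equals $1$ in degrees below $2(p-1)$ on any bundle with trivial action. This applies in particular to $TM$ and to the tangent bundles of constraints.

\begin{lemma}\label{lem:padic}
We have $I_1\in\mb Z_p$, $I_\tau\in\mb Z_p[\zeta]$, and $I_\tau\equiv I_1$ modulo $\varpi$. Consequently, if $N$ is an integer,
\begin{equation}\label{eq:count}
\varpi^{-N}I_\tau(\mc M_A(0))\equiv m_A\pmod\varpi.
\end{equation}
\end{lemma}

\begin{proof}
Choose finitely many equivariant bundles, closed under duals. They should include $L$, two bundles with difference $T$, and a bundle on which all stabilizers in $\mathbf K\times G$ act faithfully. Let $\mc R$ be the $\mb Z_p$-algebra generated by the classes $\ch_g$ of their exterior powers, inside the $\overline{\mb Q}_p$-cohomology of the inertia spaces over $1$ and $\tau$.

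On each sector a generator is an algebraic integer plus a nilpotent class. So $\mc R$ is finite over $\mb Z_p$, and hence a product of complete local rings. A sector is a $p$-sector exactly when all eigenvalues of $g$ reduce to $1$, that is, when every $\ch_g$ reduces to the rank. Thus the $p$-sectors are precisely the sectors belonging to one local factor of $\mc R$.

This factor is complete, so it contains all symmetric power series over $\mb Z_p$ in the quantities $Q-1$, where $Q$ runs over the multiplicative roots of one of our bundles. In particular it contains $\varphi(\ch_gL)\,\mf T_g(T)/\Td_g(T)$. Hence $I_h$, for $h=1,\tau$, is the value of one $\mb Z_p$-linear combination of virtual characters. The proof of Proposition \ref{prop:count} now gives \eqref{eq:count}.
\end{proof}

\begin{lemma}\label{lem:order}
On every $p$-sector of $\Mbar_{0,2}(M,A)$ or $\mc M_A(0)$ we have $g^p=1$. A $p$-sector of $\Mbar_{0,2}(M,A)$ with $g\neq1$ has smaller virtual dimension than $\Mbar_{0,2}(M,A)$.
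\end{lemma}

\begin{proof}
Suppose $g$ has order $p^r$ with $r\ge2$. Then $g^{p^{r-1}}$ fixes the marked points. By stability it cannot be the identity on all nonconstant components. So $g$ has a free orbit on a nonconstant component. By monotonicity $c_1(A)\ge p^2>p(n+1)$, which is excluded.

Now consider a $p$-sector of $\Mbar_{0,2}(M,A)$ with $e$ unbalanced nodes and with $s\geq1$ pieces on which $g$ acts nontrivially. Such a piece has no special points except its ends, so it is nonconstant. At most one of its ends is a new marked point. By Lemma \ref{lem:sector}(2), the complex virtual dimension of the sector is at most
\[
(n-1)+\sum_vc_1(B_v)+s-e\ \le\ (n-1)+c_1(A)-(p-2)s.\qedhere
\]
\end{proof}

\subsection{Stems}

A {\bf stem} is a piece on which $g$ acts nontrivially. We meet two kinds.

A stem in a two-pointed curve has its quotient in $\Mbar_{0,2}(M,B)$, with $B\ne0$. The map \eqref{eq:cover} then has degree $1/p$, because the deck transformations are automorphisms.

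In a $p$-sector of $\mc M_A(0)$ over $\tau$, one stem contains the points $z_1,\dots,z_p$. Its quotient lies in $\Mbar_{0,3}(M,B)$, and \eqref{eq:cover} has degree $1$. We count the summand $-\rho$ as part of the tangent bundle of this stem.

In both cases $c_1(B)\le n$. So the complex virtual dimension of the space of stems is at most $2n<p-1$.

Let $\xi$ be the eigenvalue of $g$ on the tangent line at the end $x_1$. Define power series
\begin{equation}\label{eq:alpha}
l_j(x)=\log\frac{\y(\xi^{-j}e^x)}{\y(\xi^{-j})},\qquad\alpha_\xi(x,z)=\sum_{j=1}^{p-1}\kappa_j(-z\partial_x)\,l_j(x),
\end{equation}
where $m=p$ in $\kappa_j$. Define classes on $M$ by
\[
\mc A(z)=\sum_{i=1}^n\alpha_\xi(r_i,z)-\alpha_\xi(0,z),\qquad R_\xi(z)=\exp\mc A(z).
\]
By \eqref{eq:LT},
\begin{equation}\label{eq:suml}
\sum_jl_j(x)=O(x^{p-1}).
\end{equation}

\begin{lemma}\label{lem:stem}
On the virtual class of a space of stems, $\mf T_g(T)=p^{-c_1(B)}\Omega_\xi$, where
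\[
\Omega_\xi=\ev_1^*R_\xi(-\psi_1)\cdot\ev_2^*R_\xi(\psi_2)^{-1}\cdot\exp\iota_*\Big(\frac{\mc A(-\psi'')-\mc A(\psi')}{-\psi'-\psi''}\Big).
\]
\end{lemma}

\begin{proof}
The invariant part of $T$ contributes $1$. Each nontrivial eigenbundle has rank $c_1(B)$: the rank of $W_j$ is $c_1(B)$ for two marked points and $c_1(B)+1$ for three, and in the latter case $\rho$ is subtracted. So the constant term is $\prod_j\y(\xi^{-j})^{-c_1(B)}=p^{-c_1(B)}$.

The logarithm of the remaining factor is minus the sum of $l_j$ over the Chern roots of the $j$-th eigenbundle, summed over $j$. This is linear in the Chern characters. By \eqref{eq:suml}, the summand $\ch W_0+\eta$ of Lemma \ref{lem:grr} contributes nothing, since it does not depend on $j$. A term $e^x\kappa_j(\psi)$ of \eqref{eq:grr} is turned by $l_j$ into $\kappa_j(\psi\partial_x)l_j(x)$. Adding up gives $\log\Omega_\xi$.
\end{proof}

\subsection{Tails}

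Let $L_2$ be the cotangent line at the second marked point. For $a\in H^*(M;\mb Q)$ define a meromorphic function of $Q$ on the $p$-adic disc $|Q-1|<1$:
\begin{equation}\label{eq:J}
\mc J_a(Q)=a+\sum_{A\ne0}q^A\sum_{\substack{p\text{-sectors of}\\ \Mbar_{0,2}(M,A)}}(\ev_2)_*\frac{\ev_1^*a\cdot\mf T_g(T)}{\y(Q\cdot\ch_gL_2^{-1})}.
\end{equation}
We use $y=\y(Q)$ as the coordinate on this disc, and put
\[
\delta=p+y^{p-1},\qquad Z=y\delta=\y(Q^p).
\]
The zeros of $\delta$ are the primitive $p$-th roots of unity $Q=\xi$. We give $y$ degree two.

\begin{lemma}\label{lem:J}
Let $a\in H^*(M;\mb Z_{(p)})$ be homogeneous.
\begin{enumerate}
\item Each coefficient of $\mc J_a$ lies in $H^*(M;\mb Z_p)[[y]][Z^{-1}]$.
\item The Laurent expansion of $\mc J_a$ at $y=0$ is $S(q,y)a$ plus terms of degree greater than $|a|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Lambda=\ch_gL_2$. We have
\[
\frac1{\y(Q\Lambda^{-1})}=\frac{p+\y(Q\Lambda^{-1})^{p-1}}{\y(Q^p\Lambda^{-p})}.
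\]
The denominator on the right is $Z-\y(\Lambda^p)$ times a unit of $\mb Z_p[[y,\Lambda-1]]$. The class $\y(\Lambda^p)$ is nilpotent by Lemma \ref{lem:order}. So after multiplication by a power of $Z$, the left side is given by an element of $\mb Z_p[[y,\Lambda-1]]$.

If $a$ and $c$ are classes of constraints, each coefficient of the pairing with $c$ is therefore a number $I_1$ of the constrained moduli space. Now (1) follows from Lemmas \ref{lem:padic} and \ref{lem:constraint} and Poincar\'e duality.

For (2), the lowest order term of the sector $g=1$ is \eqref{eq:S}. The other sectors have smaller virtual dimension, so they contribute in higher degree.
\end{proof}

Fix a primitive $p$-th root of unity $\xi$ and use the local coordinate $z$ given by $Q=\xi e^{z/p}$. Let $\bt_a^\xi(z)$ be obtained from $\mc J_a(\xi e^{z/p})$ by omitting the sectors on which $g$ acts on $L_2$ by $\xi$. It is a power series in $z$.

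By Lemma \ref{lem:sector}(3), the class $\bt_a^\xi(-\psi_1)$ is the total contribution of everything that can lie beyond the end $x_1$ of a stem with eigenvalue $\xi$, when the insertion $a$ lies on that side. Indeed, either $x_1$ is the marked point itself, or it is an unbalanced node leading to a two-pointed {\bf tail}. In the second case the smoothing line of the node has multiplicative root $\xi e^{-\psi_1/p}\,\ch_gL_2^{-1}$.

We record the class of the stem by a separate variable $\bar q^B$, with $c_1(B)\le n$. It will eventually be specialized to
\begin{equation}\label{eq:qbar}
\bar q^B=q^{pB}p^{-c_1(B)}.
\end{equation}
Assign {\bf weight} $1$ to $z$, weight $k/2$ to $H^k(M)$, weight $c_1(B)$ to $\bar q^B$, and weight $0$ to the variables $q^A$ of the tails. Then $S(\bar q,z)$ preserves weights, and $\bt_a^\xi$ has nonnegative weight. Write $\approx$ for equality modulo terms of weight at least $p-1$.

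A term containing $z^i$ with $i\le0$ has weight at most $2n$. Hence \emph{the relation $\approx$ does not affect polar parts or constant terms in $z$}.

\begin{prop}\label{prop:stem}
There are power series $f_a^\xi(z)$ such that
\begin{equation}\label{eq:pole}
R_\xi(z)\,\mc J_a(\xi e^{z/p})\approx S(\bar q,z)\,f_a^\xi(z).
\end{equation}
For constraints with classes $a,b,c$, where $|a|+|b|+|c|$ is even, we have
\begin{equation}\label{eq:three}
\sum_Aq^AI_\tau(\mc M_A(0))=u_b\,\big(b\ast_{\bar q}f_a^\zeta(0),\ f_c^{\zeta^{-1}}(0)\big).
\end{equation}
Here $u_b$ is a constant of the form $\varpi^{(p-1)|b|/2}(\sigma_b+O(\varpi))$.
\end{prop}

\begin{proof}
Write $R=R_\xi$ and $\bt=\bt_a^\xi$. In an omitted sector, the second marked point is the end $x_2$ of a stem with eigenvalue $\xi$ at $x_1$. There $Q\cdot\ch_gL_2^{-1}=e^{(z-\psi_2)/p}$, and by \eqref{eq:LT}
\[
\frac{1}{\y(e^{(z-\psi_2)/p})}=\frac p{z-\psi_2}+O\big((z-\psi_2)^{p-2}\big).
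\]
The factor $p$ cancels the degree of \eqref{eq:cover}. By Lemmas \ref{lem:sector} and \ref{lem:stem},
\begin{equation}\label{eq:rec}
\mc J_a(\xi e^{z/p})\approx\bt(z)+\sum_{B\ne0}\bar q^B(\ev_2)_*\frac{\Omega_\xi\cdot\ev_1^*\bt(-\psi_1)}{z-\psi_2}.
\end{equation}

Next expand the exponential in $\Omega_\xi$. The normal line of a boundary divisor has first Chern class $-\psi'-\psi''$. So the exponential is the sum, over all chains of nodes between $x_1$ and $x_2$, of the pushforward of one factor $V(\psi',-\psi'')$ for each node, where
\[
V(\psi,z)=\frac{R(z)R(\psi)^{-1}-1}{z-\psi}.
\]
For a kernel $K$, abbreviate
\[
\mc B[\mathbf s;K]=\sum_{B\ne0}\bar q^B(\ev_2)_*\big(\ev_1^*\mathbf s(-\psi_1)\cdot\ev_2^*K(\psi_2,z)\big).
\]
Define the power series $\mathbf s$ recursively by $\mathbf s=R\,\bt+\mc B[\mathbf s;V]$. By the splitting axiom, $\mathbf s$ sums up everything on the $x_1$-side of a given vertex of the chain. Hence the right side of \eqref{eq:rec} is $\bt+\mc B[\mathbf s;R(\psi)^{-1}/(z-\psi)]$. Multiplying it by $R(z)$ gives
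\[
R\,\bt+\mc B\Big[\mathbf s;\ V+\frac1{z-\psi}\Big]=\mathbf s+\mc B\Big[\mathbf s;\ \frac1{z-\psi}\Big].
\]
By \eqref{eq:tangent} this equals $S(\bar q,z)f_a^\xi(z)$ for a power series $f_a^\xi$. This proves \eqref{eq:pole}.

A $p$-sector of $\mc M_A(0)$ over $\tau$ consists of a three-pointed stem and possibly a tail at each end. The eigenvalue is $\zeta$ at the input end and $\zeta^{-1}$ at the output end. The constraint $Y_b^p$ contributes the insertion $b$, multiplied by the class $\mf T_g$ of the moving part of $T(Y_b^p)-T(M^p)$. By \eqref{eq:suml} this class is a constant $u_b$; for even $|b|$ it is $p^{|b|/2}$. The excess intersection formula computes $\St(b)$ from the inverse equivariant Euler class of the same virtual bundle. Since $\y(\zeta^j)\equiv j\varpi$ modulo $\varpi^2$, the constant $u_b$ has the stated form. So the left side of \eqref{eq:three} is
\[
u_b\sum_B\bar q^B\int_{[\Mbar_{0,3}(M,B)]^{\rm vir}}\Omega_\zeta\cdot\ev_1^*\bt_a^\zeta(-\psi_1)\cdot\ev_3^*b\cdot\ev_2^*\bt_c^{\zeta^{-1}}(-\psi_2).
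\]

Expand $\Omega_\zeta$ into chains again, and single out the vertex carrying $b$. The $x_1$-side sums to the series $\mathbf s$ for $(a,\zeta)$. The identity $\kappa_j(\psi)+\kappa_{p-j}(-\psi)=1$ and \eqref{eq:suml} give $R_{\zeta^{-1}}(z)\approx R_\zeta(-z)^{-1}$. Hence the $x_2$-side sums to the series $\mathbf s$ for $(c,\zeta^{-1})$. Now \eqref{eq:three} follows from \eqref{eq:trr}.
\end{proof}

\section{Proof of Theorem \ref{thmb}}\label{sec5}

Formula \eqref{eq:three} still contains the tails, which can be complicated trees of multiple covers. We do not compute them. Instead we show that $f_a^\zeta(0)$ is essentially the value at $y=\varpi$ of a Laurent series with integral coefficients. Its leading $\varpi$-adic term can then be read off at $y=0$, where by Lemma \ref{lem:J} only the untwisted sector matters.

\subsection{An integral Gamma class}

Let $P_k(Y)$ be the polynomial with $P_k(0)=0$ and $P_k(Y-1)-P_k(Y)=Y^k$. It has degree $k+1$. Expanding $Y^k$ in falling factorials shows that
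\begin{equation}\label{eq:Pk}
\mathrm{lcm}(1,\dots,k+1)\cdot P_k\in\mb Z[Y].
\end{equation}

Consider the series
\[
u(X,y)=-y^{1-p}\prod_{j=1}^{p-1}\y(e^{yX}Q^{-j}).
\]
Modulo $X^{p-1}$, each factor of the product is an integral series divisible by $y$. So $u$ has coefficients in $\mb Z_p[[y]]$ modulo $X^{p-1}$. By \eqref{eq:LT}, it is congruent to $1$ at the zeros of $\delta$. Since $\delta$ is a prime element of $\mb Z_p[[y]]$, it divides $u-1$ modulo $X^{p-1}$.

Reduce the truncated logarithm $\sum_{m=1}^{p-1}(-1)^{m-1}(u-1)^m/m$ modulo $X^{p-1}$, and call the result
\[
\lambda=\sum_{k=0}^{p-2}\lambda_k(y)X^k,\qquad\lambda_k\in\delta\,\mb Z_p[[y]].
\]
By \eqref{eq:Pk}, the polynomial
\[
\gamma(X,y)=\sum_{k=0}^{p-2}\lambda_k\,\delta^kP_k(X/\delta)
\]
has coefficients in $\mb Z_p[[y]]$. It satisfies $\gamma(0,y)=0$ and $\gamma(X-\delta,y)-\gamma(X,y)=\lambda$. Define
\[
\widehat R(y)=\exp\sum_{i=1}^n\gamma(r_i/y,\,y)\in H^*(M;\mb Z_p)((y)).
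\]
This class is integral because $n<p$, and all its terms have nonnegative degree. Its part of degree zero is $\widehat R_0(y)=\exp\sum_i\gamma(r_i/y,0)$. The next two lemmas describe $\widehat R$ near $Q=\xi$ and near $Q=1$.

\begin{lemma}\label{lem:atxi}
Substitute $y=\y(\xi e^{z/p})$, and let $s_\xi(z)=\log(-y^{p-1}/p)$, a series without constant term. There is a scalar power series $\varepsilon(z)$ with $\varepsilon(0)=1$ such that
\[
\widehat R\approx\varepsilon(z)\,e^{s_\xi c_1/z}\,R_\xi(z).
\]
\end{lemma}

\begin{proof}
Work with power series in $x,z$ modulo total degree $p-1$. Let $\Delta\phi(x)=\phi(x-z)-\phi(x)$. By \eqref{eq:alpha} and \eqref{eq:suml},
\[
\Delta\alpha_\xi=\sum_j\big(l_j(x-jz/p)-l_j(x)\big)\equiv\log\Big(\frac1p\prod_j\y(e^xQ^{-j})\Big)=\log u(x/y,y)+s_\xi.
\]
On the other hand, $y\delta=\y(e^z)=z+O(z^p)$. Therefore
\[
\Delta\gamma(x/y,y)\equiv\lambda\equiv\log u(x/y,y).
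\]
The operator $\Delta$ preserves total degree, and it is injective on series divisible by $x$. Hence
\[
\gamma(x/y,y)\equiv\alpha_\xi(x,z)-\alpha_\xi(0,z)+x\,s_\xi/z.
\]
Sum over the Chern roots and exponentiate. The scalar factor is $\varepsilon=e^{(1-n)\alpha_\xi(0,z)}$, and $\alpha_\xi(0,0)=0$.
\end{proof}

\begin{lemma}\label{lem:atone}
There are classes $\eta_j\in H^{2j}(M;\mb Z_p)$ such that
\[
\Gamma_p(TM/t)^{-1}=\Big(1+p^{p-2}\sum_{j\ge1}\frac{\eta_j}{(pt)^j}\Big)\,\widehat R_0(t).
\]
\end{lemma}

\begin{proof}
At $y=0$ we have $\delta=p$ and $u(X,0)=-\prod_{j=1}^{p-1}(X-j)$. For $X\in p\mb Z_p$ the latter equals $\Gamma_p(X)/\Gamma_p(X-p)$. So the function
\[
\beta(X)=-\log\Gamma_p(X)-\gamma(X,0)
\]
satisfies $\beta(0)=0$ and
\[
\beta(pY-p)-\beta(pY)=\log u(pY,0)-\lambda(pY,0)=\sum_k\beta_kY^k,
\]
where the last equality defines the numbers $\beta_k$.

For $k\le p-2$, the coefficient $\beta_k$ comes from the omitted terms $(u-1)^m/m$ with $m\ge p$. Its valuation is therefore at least $p-1$. For $k\ge p-1$ we have $\beta_k=-p^kk^{-1}\sum_{j=1}^{p-1}j^{-k}$, whose valuation is at least $k-v_p(k)$.

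By \eqref{eq:Pk}, the series $\sum_k\beta_kP_k(Y)$ converges on $\mb Z_p$ and has coefficients in $p^{p-2}\mb Z_p$. It agrees with $\beta(pY)$ at all integers, hence everywhere on $\mb Z_p$. Substitute $Y=r_i/(pt)$, sum over $i$, and exponentiate.
\end{proof}

\subsection{Cancellation of poles}

Let $F_y$ be the substitution $F$ with $t$ replaced by $y$. For homogeneous $a\in H^*(M;\mb Z_{(p)})$ define
\[
\widehat f_a(y)=S(F_y(q),Z)^{-1}\,\widehat R(y)\,\mc J_a.
\]

\begin{prop}\label{prop:int}
The function $\widehat f_a$ has the following properties.
\begin{enumerate}
\item It is regular at every primitive $p$-th root of unity $Q=\xi$. Its value there is $\exp\big(s_\xi'(0)\,c_1\ast_{\bar q}\big)f_a^\xi(0)$.
\item Each of its coefficients lies in $H^*(M;\mb Z_p)((y))$.
\item All its terms have degree at least $|a|$. Its part of degree $|a|$ is $\Psi(y)a$, where
\[
\Psi(t)=S(F(q),pt)^{-1}\,\widehat R_0(t)\,S(q,t).
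\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $s=s_\xi$, and let $\partial\bar q^B=c_1(B)\bar q^B$. Since $s/z$ is a power series, we may exponentiate \eqref{eq:div}. This gives
\[
e^{sc_1/z}\,S(\bar q,z)=S(e^{-s\partial}\bar q,z)\,U(z),\qquad U=e^{-s\partial}\exp\Big(\frac sz\,(z\partial+c_1\ast_{\bar q})\Big).
\]
The operator $U$ is a power series in $z$, with $U(0)=\exp(s'(0)\,c_1\ast_{\bar q})$. Under the specialization \eqref{eq:qbar}, $e^{-s\partial}\bar q^B$ becomes $F_y(q^B)$. Also $Z=z(1+O(z^{p-1}))$. Thus \eqref{eq:pole} and Lemma \ref{lem:atxi} give
\[
\widehat f_a\approx\varepsilon(z)\,U(z)\,f_a^\xi(z).
\]
This proves (1).

The operator $S(F_y(q),Z)^{-1}$ involves only classes with $c_1(B)\le n<p$, so its coefficients are integral. By Lemma \ref{lem:J}(1), the coefficients of $\widehat f_a$ lie in $H^*(M;\mb Z_p)[[y]][y^{-1},\delta^{-1}]$. By (1) they have no poles at the zeros of the prime element $\delta$. So $\delta$ need not be inverted, which proves (2).

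Finally, $Z=py$ up to terms of higher degree. So (3) follows from Lemma \ref{lem:J}(2).
\end{proof}

In particular $\Psi$ has integral coefficients. By Lemma \ref{lem:atone},
\[
\Phi^{-1}=\Big(1+p^{p-2}\,S(F(q),pt)^{-1}\sum_j\frac{\eta_j}{(pt)^j}\;S(F(q),pt)\Big)\,\Psi.
\]
The operator multiplied by $p^{p-2}$ has degree zero. Its entries are therefore integral combinations of monomials $F(q^B)(pt)^{-m}$ with $m\le c_1(B)+n\le2n$. Since $p-2>2n$, we conclude that $\Phi^{-1}$ is integral and
\begin{equation}\label{eq:PsiPhi}
\Phi^{-1}\equiv\Psi\pmod p.
\end{equation}

Morita's function satisfies $\Gamma_p(x)\Gamma_p(-x)=1$ on $p\mb Z_p$, and $F$ is even in $t$. So \eqref{eq:unit} gives
\begin{equation}\label{eq:Phiunit}
\big(\Phi(t)\,a,\ c\big)=\big(a,\ \Phi(-t)^{-1}c\big).
\end{equation}
Hence $\Phi$ is integral as well.

\subsection{Conclusion}

By Lemma \ref{lem:constraint}, it suffices to check the matrix entries of \eqref{eq:main} when $a,b,c$ are classes of constraints. If $|a|+|b|+|c|$ is odd, both sides vanish. Suppose it is even.

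By \eqref{eq:LT} we have $\y(\zeta^{-1})=-\varpi$ and $s_{\zeta^{-1}}(z)=s_\zeta(-z)$. So the two exponential factors in Proposition \ref{prop:int}(1) are inverse to each other. They are self-adjoint and commute with $b\ast_{\bar q}$, so they cancel in \eqref{eq:three}. Thus
\[
\sum_Aq^AI_\tau(\mc M_A(0))=u_b\,\big(b\ast_{F_y}\widehat f_a(y),\ \widehat f_c(-y)\big)\Big|_{y=\varpi}.
\]

By Proposition \ref{prop:int} and \eqref{eq:N}, the coefficient of $q^A$ in the pairing on the right has the form
\[
y^{N-(p-1)|b|/2}\,\big(\mu_A+y\,\phi(y)\big),\qquad\mu_A\in\mb Z_p,\quad\phi\in\mb Z_p[[y]].
\]
Here $\mu_A\,t^{N-(p-1)|b|/2}$ is the coefficient of $q^A$ in $(b\ast_F\Psi(t)a,\Psi(-t)c)$. Setting $y=\varpi$ and using the form of $u_b$, we find
\[
\varpi^{-N}I_\tau(\mc M_A(0))\equiv\sigma_b\,\mu_A\pmod\varpi.
\]
By \eqref{eq:count}, $m_A\equiv\sigma_b\mu_A$ modulo $p$. Combining this with \eqref{eq:mA}, \eqref{eq:PsiPhi} and \eqref{eq:Phiunit} gives
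\[
(Q\Sigma_b(a),c)\equiv\big(\St(b)\ast_F\Phi(t)^{-1}a,\ \Phi(-t)^{-1}c\big)=\big(\Phi(\St(b)\ast_F\Phi^{-1}a),\ c\big)
\]
modulo $p$. Theorem \ref{thmb} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:small}]
The first assertion holds because \eqref{eq:div} determines $S$. For the second, suppose all invariants $\langle\pt,a,c\rangle_A$ with $A\ne0$ vanish. Then the operators $\pt\ast$ and $\pt\cup$ are equal. This operator commutes with $c_1\ast$ and with $c_1\cup$, hence with $S$ by \eqref{eq:div}, and hence with $\Phi$. So \eqref{eq:main} gives $Q\Sigma_{\pt}=\St(\pt)\cup$.
\end{proof}

\end{document}
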